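\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ch}{\mathsf{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}

\title{Learning Markov random fields with latent variables\\ under a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
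Boltzmann machines and other undirected models with latent variables are
fitted by running a Gibbs sampler, both freely and with observed variables
clamped. Learning guarantees for these models have required restrictions such
as a tree-like graph, small latent components, or ferromagnetic interactions.
We show that a spectral gap for the clamped samplers is enough. For every
Markov random field of bounded degree, or of bounded order and width, with
such a gap, the law of the $p$ observed variables can be learned to total
variation error $\eps$ in time $\exp(\operatorname{polylog}(p/\eps))$. The
graph is unknown, the number and arrangement of the latent variables are
arbitrary, and correlations need not be summable. The result covers deep
Boltzmann machines with couplings of both signs, including models far outside
the tree uniqueness regime. Its main ingredient is an approximation theorem:
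given the observed variables, the conditional law of any single variable is
close to a polynomial of polylogarithmic degree \emph{in the observed variables
alone}. We prove this by pinning each observed variable with probability $t$
and extrapolating to $t=1$. Two statistical query lower bounds complement the
result. Quasi-polynomial cost is unavoidable under our assumptions, and the
cost is exponential if only the unclamped sampler has a gap.
\end{abstract}

\section{Introduction}

Boltzmann machines were introduced by \citet{ackley}, and their layered
versions were among the first deep generative models \citep{salakhutdinov}.
They are Markov random fields in which only some variables are observed. Their
standard training procedure compares two Gibbs samplers, one running freely and
one with the observed variables clamped to the data. If both mix rapidly, the
gradient of the likelihood can be estimated. The likelihood is not concave,
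however, so this does not explain whether the distribution can be learned.

We study that question here. We are given
\[
 X^{(1)},\ldots,X^{(n)}\overset{\mathrm{i.i.d.}}{\sim}\mu^\star ,
\]
where $\mu^\star$ is the marginal on $[q]^p$ of an unknown Markov random field
with any finite number of latent variables. The goal is to produce a
distribution that is close to $\mu^\star$ in total variation, and that can be
evaluated and sampled.

Without latent variables, efficient estimators are available at every
temperature \citep{bresler15,klivans}. With latent variables the problem is
hard in general \citep{bogdanov}. \citet{bkm} asked which natural families
remain tractable. They gave an algorithm for ferromagnets with bounded Markov
blankets, expressed doubt that any natural tractable family exists without
ferromagneticity, and left the case of deep architectures open. The difficulty
is that summing out a large connected set of latent variables destroys the
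Markov property. Each observed variable then interacts with all the others, at
all orders.

We show that rapid mixing of the clamped samplers defines such a family,
provided that quasi-polynomial time is allowed. Write $X_A$ for the variables
in a set $A$. For a set $S$ of observed variables and a function $f$ of a
single variable, consider the curve
\begin{equation}\label{eq:curve}
 t\ \longmapsto\ \sum_{A\subseteq S}t^{|A|}(1-t)^{|S|-|A|}\,\E[f\mid X_A],
 \qquad 0\le t\le1 .
\end{equation}
It joins the mean of $f$ to the regression function $\E[f\mid X_S]$ that we
want to estimate. The gap has two consequences for this curve. Away from $t=1$,
its values are close to low-degree polynomials in $X_S$. On the whole interval,
it is close to a low-degree polynomial in $t$. The second property carries the
first to the endpoint. It follows that $\mu^\star$ can be learned by least
squares, with sample size and running time
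\[
 \exp\bigl((\log(p/\eps))^{O(1)}\bigr),
\]
where the exponent depends on the gap and not on the number of latent
variables.

\subsection{Contributions}

\begin{enumerate}[leftmargin=1.5em,itemsep=3pt]
\item \emph{Low-degree approximation in the observed variables.}
If the clamped samplers have gap $\gamma$, then each conditional probability
given observed variables is within $\eps$ in $L^2$ of a polynomial of degree
$(\log(1/\eps))^{O(1/\gamma)}$ in those variables (Theorem~\ref{thm:approx}).
The degree does not depend on the size of the model. Higher-order interactions
and general alphabets are allowed, as are hard constraints when the degree is
bounded.

\item \emph{An end-to-end learning guarantee.}
Polynomial regression learns $\mu^\star$ in total variation in
quasi-polynomial time (Theorem~\ref{thm:learn}). We assume no girth, sign,
nondegeneracy or identifiability condition. In particular, marginals of
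polylogarithmic order determine $\mu^\star$ up to small error
(Corollary~\ref{cor:marginals}).

\item \emph{Deep models beyond correlation decay.}
The guarantee applies to every Boltzmann machine of bounded degree or width
whose coupling matrix has its spectrum in an interval of length less than one.
On graphs of degree $\Delta$ this admits couplings of order $\Delta^{-1/2}$,
whereas tree uniqueness requires order $\Delta^{-1}$.

\item \emph{Lower bounds.}
Statistical query algorithms have cost $p^{\Omega(\log p)}$ under our
assumptions (Theorem~\ref{thm:quasi}). Their cost is $e^{\Omega(p)}$ if the gap
is assumed only for the unclamped sampler (Theorem~\ref{thm:unclamped}).
\end{enumerate}

\subsection{Literature review}

Earlier learning guarantees restrict the latent part of the model.
\citet{bms} treat well-separated hidden vertices. \citet{anandkumar} allow
many hidden vertices, but require both large girth and correlation decay.
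\citet{bkm} and \citet{goel} treat ferromagnets with bounded Markov blankets,
and \citet{gkk} treat a single hidden layer. Several of these works recover the
graph and run in polynomial time, which we do not. To our knowledge, none of
them covers connected latent graphs of unbounded size with short cycles and
couplings of both signs. On the negative side, \citet{risteski} show that
learning to sample is hard beyond the spectral threshold, even when all spins
are observed.

The closest technical work concerns low-degree approximation under Gibbs
measures. \citet{cgmv} and \citet{feng} use it for supervised learning from
inputs drawn from a graphical model. In particular, \citet{cgmv} use Poincar\'e
inequalities to prove a decay estimate for functions orthogonal to low-degree
polynomials. Proposition~\ref{prop:decay} is an estimate of that type. We give
its proof because we need it for marginals that are no longer Markov. It rests
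on the comparison of up and down walks of \citet{kaufman} and \citet{alev}, and
has a continuous analogue in the spectral monotonicity of \citet{klartag}. Such
an estimate degenerates at $t=1$, which is the point that matters for density
estimation. Conditional probabilities can also be approximated through local
samplers \citep{liu} or zero-free regions \citep{barvinok}. These methods use
conditions under which influences are summable, and a spectral gap does not
imply this (Example 2 below).

Three further devices come from other settings. Averages over independent pins,
with explicit binomial weights and coefficients that do not depend on $t$, are
used by \citet{kumar} to represent discrete diffusion scores. Chebyshev
approximation of a gapped projection is standard in quantum many-body theory
\citep{aklv}, as are growth bounds like Lemma~\ref{lem:growth} \citep{akl}.
Extrapolation in a noise parameter appears in population recovery
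\citep{moitrasaks}. Our contribution is to combine these ideas so as to remove
the latent variables from the approximating polynomial.

\subsection{Organization}
Section~\ref{sec:problem} describes the model and the clamped sampler, and
Section~\ref{sec:method} defines the estimator. Section~\ref{sec:theory}
contains the assumptions, examples and results, together with an outline of the
main argument. All proofs are in the appendices.

\subsection{Notation}
We write $[q]=\{1,\ldots,q\}$ and $x_{<i}=(x_1,\ldots,x_{i-1})$. Unless a
subscript is given, $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ refer to $L^2(\mu)$,
where $\mu$ is the joint law of all variables. The operator
$\Pi_A=\E[\,\cdot\mid X_A]$ is an orthogonal projection on this space. We write
$\cP_k(S)$ for the span of the functions of at most $k$ coordinates in $S$, and
call its elements polynomials of degree at most $k$. The Chebyshev polynomial
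of degree $r$ is $\Ch_r$, and $\avg$ denotes a uniform average.

\section{Problem formulation}\label{sec:problem}

\subsection{Markov random fields with latent variables}

\begin{definition}[Latent Markov random field]
Let $V$ be a finite set containing $[p]$, and let $q\ge2$. Given a collection
$\mathcal C$ of subsets of $V$ and potentials $\psi_C\ge0$, let $X$ have law
\[
 \mu(x)\propto\prod_{C\in\mathcal C}\psi_C(x_C),\qquad x\in[q]^V .
\]
The variables in $[p]$ are \emph{observed} and the others are \emph{latent}.
The \emph{observed law} $\mu^\star$ is the law of $X_{[p]}$.
\end{definition}

The learner is not told $|V|$, $\mathcal C$ or the potentials. These are in
general not identifiable from $\mu^\star$, and we do not try to recover them.

\subsection{The clamped Gibbs sampler}

Fix $A\subseteq[p]$. The sampler clamped on $A$ leaves $X_A$ unchanged and
resamples every other variable, at rate one, from its conditional law given the
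rest. Its generator is $-L_A$, where
\begin{equation}\label{eq:generator}
 L_A=\sum_{v\in V\setminus A}Q_v,\qquad Q_v=\Id-\Pi_{V\setminus\{v\}} .
\end{equation}
Each $Q_v$ is an orthogonal projection that annihilates functions not depending
on $x_v$. Hence $L_A$ is positive semidefinite and annihilates every function of
$X_A$. The sampler is used only in the analysis.

\section{Method}\label{sec:method}

\subsection{Polynomial regression}

The law $\mu^\star$ is determined by the regression functions
\[
 m_{i,a}(x_{<i})=\Pr(X_i=a\mid X_{<i}=x_{<i}),\qquad i\in[p],\ a\in[q].
\]
Given a degree $k$, compute a least squares fit
\[
 \widetilde m_{i,a}\in\operatorname*{arg\,min}_{h\in\cP_k([i-1])}
 \sum_{l=1}^n\Bigl(\one\{X_i^{(l)}=a\}-h\bigl(X^{(l)}_{<i}\bigr)\Bigr)^2 ,
\]
and let $\widehat m_{i,a}$ be its truncation to $[0,1]$. The space
$\cP_k([i-1])$ is spanned by at most $(1+pq)^k$ indicators of partial
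assignments, so each fit requires solving one linear system of that size.

\subsection{Sequential sampling}

The estimator is
\begin{equation}\label{eq:estimator}
 \widehat\mu(x)=\prod_{i=1}^p
 \frac{\widehat m_{i,x_i}(x_{<i})}{\sum_{a}\widehat m_{i,a}(x_{<i})},
\end{equation}
where a factor with zero denominator is replaced by $1/q$. It is normalized,
and we can sample from it exactly by drawing the coordinates in order.

\section{Theoretical results}\label{sec:theory}

Our first assumption is one of the two usual locality conditions for fully
observed models.

\begin{assumption}[Local interactions]\label{ass:local}
One of the following holds.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item \emph{Bounded degree.} Each vertex shares a set of $\mathcal C$ with at
most $\Delta$ other vertices, where $\Delta\ge1$.
\item \emph{Bounded order and width.} The potentials are positive, $|C|\le d$
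for all $C\in\mathcal C$, and $\sum_{C\ni v}\|\log\psi_C\|_\infty\le W$ for all
$v\in V$.
\end{enumerate}
\end{assumption}

This assumption enters only through the constant $D\ge1$ of
Lemma~\ref{lem:growth}. That constant depends only on $(q,\Delta)$ in case (a),
and only on $(d,W)$ in case (b).

\begin{assumption}[Clamped spectral gap]\label{ass:gap}
There is $\gamma\in(0,1]$ such that, for every $A\subseteq[p]$ and
$F\in L^2(\mu)$,
\begin{equation}\label{eq:gap}
 \gamma\,\|F-\Pi_AF\|^2\le\ip{F}{L_AF}=\sum_{v\notin A}\|Q_vF\|^2 .
\end{equation}
\end{assumption}

\begin{remark}[Interpretation of the gap]
Inequality \eqref{eq:gap} says that the Gibbs sampler has relaxation time at
most $1/\gamma$ whenever a set of observed variables is fixed at feasible
values. Nothing is assumed about fixing latent variables.
\end{remark}

\paragraph{Examples.}
In each of the following families, any subset of the vertices may be latent.

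\smallskip\noindent\emph{1. Weakly dependent fields.}
Suppose that changing one variable changes the single-site conditional laws of
the others by a total of at most $\alpha<1$ in total variation. This condition
of Dobrushin type is preserved by clamping. Path coupling then gives
\eqref{eq:gap} with $\gamma=1-\alpha$ \citep[Theorem~13.1]{levin}.

\smallskip\noindent\emph{2. Boltzmann machines.}
Let $\mu(x)\propto\exp(\frac12x^\top Jx+b^\top x)$ on $\{\pm1\}^V$.
\citet{eldan} prove a spectral gap of at least
\[
 \gamma=1-\bigl(\lambda_{\max}(J)-\lambda_{\min}(J)\bigr)
\]
for every $b$, whenever this number is positive. Clamping changes $b$ and
replaces $J$ by a principal submatrix, so Assumption~\ref{ass:gap} holds. The
number of layers plays no role. For example, every $\Delta$-regular bipartite
graph with $\Delta\geq3$ has a signing with spectral norm at most
$2\sqrt{\Delta-1}$ \citep{marcus}. With these signs we may take couplings of any
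magnitude $\beta<1/(4\sqrt{\Delta-1})$. The same range is allowed on trees of
maximum degree $\Delta$. For large $\Delta$ it contains values with
$(\Delta-1)\tanh\beta>1$. On a regular tree with $b=0$, the sum of the
correlations with the root then grows exponentially with the height.

\smallskip\noindent\emph{3. Spectrally independent spin systems.}
On graphs of bounded degree, spectral independence \citep{anari} together with
bounded marginals gives a constant gap under all pinnings \citep{chen}. This
includes the hard-core model below its uniqueness threshold and the
monomer--dimer model at every fixed activity.

\subsection{Low-degree approximation}

For $\eps\in(0,1)$, define
\begin{equation}\label{eq:degree}
 k(\eps)=\Biggl\lceil\Bigl(\frac{68D}{\gamma}\log\frac{14}{\eps}\Bigr)^{5/\gamma}\Biggr\rceil .
\end{equation}

\begin{theorem}[Approximation in the observed variables]\label{thm:approx}
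Suppose that Assumptions~\ref{ass:local} and~\ref{ass:gap} hold. For every
$S\subseteq[p]$, $v\in V$, $a\in[q]$ and $\eps\in(0,1)$, there is
$h\in\cP_{k(\eps)}(S)$ such that
\[
 \bigl\|\Pr(X_v=a\mid X_S)-h(X_S)\bigr\|\le\eps .
\]
\end{theorem}

The vertex $v$ may be latent, so the theorem also applies to posterior
marginals. The polylogarithmic dependence on $1/\eps$ is essential for density
estimation, because the errors of $p$ conditional laws accumulate.

\subsection{Proof technique}

Fix $S\subseteq[p]$ and $f=\one\{X_v=a\}$. Let $\E_t$ denote expectation over a
random set $A\subseteq S$ that contains each element independently with
probability $t$. By duality, it suffices to bound $\ip{g}{f}$ for every unit
vector $g=g(X_S)$ orthogonal to $\cP_k(S)$. Pairing $g$ with the curve
\eqref{eq:curve} gives
\begin{equation}\label{eq:Phi}
 \Phi(t)=\E_t\ip{g}{\Pi_Af},\qquad \Phi(1)=\ip{g}{f}.
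\end{equation}

\paragraph{Decay away from the endpoint.}
Since $g$ is orthogonal to $\cP_k(S)$, no $k$ coordinates say anything about its
conditional mean. The first proposition shows that this remains nearly true for
a random set containing most of the coordinates.

\begin{proposition}[Decay under partial pinning]\label{prop:decay}
Suppose that Assumption~\ref{ass:gap} holds. Let $g=g(X_S)$ be orthogonal to
$\cP_k(S)$, and let $\delta\in(0,1)$. For $0\le t\le1-\delta$,
\[
 \E_t\|\Pi_Ag\|^2\le2\exp\Bigl(-\frac k2\Bigl(\frac\delta4\Bigr)^{2/\gamma}\Bigr)\|g\|^2 .
\]
\end{proposition}

\paragraph{A polynomial in the pins.}
The projection $\Pi_A$ depends on all the pins at once. In contrast, the
generator $L_A$ is an affine function of the indicators $\one\{u\in A\}$. We
therefore replace the former by a polynomial in the latter. The norm of $L_A$
can be as large as $|V|$, so the approximation must use the locality of $f$.

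\begin{proposition}[Approximate projection]\label{prop:krylov}
Suppose that Assumptions~\ref{ass:local} and~\ref{ass:gap} hold. For each
$r\ge1$ there is a univariate polynomial $P_r$ of degree $r$, depending only on
$(r,\gamma,D)$, such that for all $A\subseteq[p]$,
\[
 \|P_r(L_A)f-\Pi_Af\|\le6\exp\Bigl(-\sqrt{\frac{\gamma r}{2D}}\Bigr).
\]
\end{proposition}

The function $P_r(L_A)f$ involves latent variables, so it cannot serve as the
approximant in Theorem~\ref{thm:approx}. We use only its dependence on $A$.
Each monomial of $P_r(L_A)$ involves at most $r$ pins, and hence $\Phi$ is
uniformly close to a polynomial of degree $r$ in $t$.

\paragraph{Extrapolation.}
A polynomial of degree $r$ grows by a factor of at most $e^{4r\sqrt\delta}$
from $[0,1-\delta]$ to the point $1$. When $\delta$ is a small multiple of
$1/r$, the accuracy in Proposition~\ref{prop:krylov} outweighs this loss.
Proposition~\ref{prop:decay} then requires only a degree $k$ that is polynomial
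in $r$.

\subsection{Estimation guarantees}

\begin{theorem}[End-to-end guarantee]\label{thm:learn}
Suppose that Assumptions~\ref{ass:local} and~\ref{ass:gap} hold. Let
$\eps\in(0,1)$ and $k=k(\eps/(4pq))$. There is an absolute constant $C$ such
that the estimator \eqref{eq:estimator} satisfies
$\E\,\TV(\mu^\star,\widehat\mu)\le\eps$ whenever
\[
 \frac{n}{1+\log n}\ge C\Bigl(\frac{pq}{\eps}\Bigr)^2(1+pq)^k .
\]
Its running time is polynomial in $n$ and $(1+pq)^k$. In particular, for fixed
$q$, $D$ and $\gamma$, the observed law can be learned with sample size and
running time
\[
 \exp\Bigl(O\bigl(\log^{1+5/\gamma}(2p/\eps)\bigr)\Bigr),
\]
uniformly in the number of latent variables.
\end{theorem}

\begin{corollary}[Low-order marginals determine the law]\label{cor:marginals}
Let two models satisfy Assumptions~\ref{ass:local} and~\ref{ass:gap} with the
same constants, possibly on different graphs. If their observed laws have the
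same marginals on every set of at most $2k(\eps/(2pq))$ coordinates, then these
laws are within $\eps$ in total variation.
\end{corollary}

\subsection{Lower bounds}

A statistical query algorithm \citep{kearns,feldman} adaptively submits
functions $\varphi:\{\pm1\}^p\to[-1,1]$. For each one it receives an arbitrary
number within $\tau$ of $\mu^\star(\varphi)$. We say that it \emph{learns} a
family if, for every member and all valid answers, its output is within $1/4$
of $\mu^\star$ in total variation with probability at least $2/3$. Its
\emph{cost} is $N/\tau^2$, where $N$ is the number of queries. Below, $c>0$ is
an absolute constant, and both families have at most $p$ latent variables.

\begin{theorem}[Quasi-polynomial cost is necessary]\label{thm:quasi}
For all large $p$, there is a family of binary models of degree at most $4$
that satisfies Assumption~\ref{ass:gap} with $\gamma=1/2$, and that no
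statistical query algorithm learns at cost less than $p^{c\log p}$.
\end{theorem}

\begin{theorem}[The unclamped gap is not enough]\label{thm:unclamped}
For infinitely many $p$, there is a family of binary models of degree at most
$450$ with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Inequality \eqref{eq:gap} holds for $A=\emptyset$ with $\gamma=c$.
\item Each observed law has uniform marginals on all sets of at most $cp$
coordinates, but is at total variation distance at least $1-e^{-cp}$ from the
uniform law.
\item No statistical query algorithm learns the family at cost less than
$e^{cp}$.
\end{enumerate}
\end{theorem}

The constructions are variants of familiar hard instances: sparse noisy
parities, as in \citet{bkm}, and noisy sparse linear codes, as in
\citet{alekhnovich}. The point here is that they have the stated gaps. Part (ii)
shows, without reference to a computational model, that
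Corollary~\ref{cor:marginals} fails if clamping is dropped.

\begin{remark}[What is not resolved]
The exponent in Theorem~\ref{thm:learn} grows with $1/\gamma$, and we do not
know whether time $p^{O(\log p)}$ is always attainable at constant accuracy. We
also do not cover dense models of unbounded width, such as the
Sherrington--Kirkpatrick model, for which our proof of Lemma~\ref{lem:growth}
does not apply.
\end{remark}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}
\bibitem[Ackley et al.(1985)]{ackley} Ackley, D., Hinton, G. and Sejnowski, T. (1985). A learning algorithm for Boltzmann machines. \emph{Cognitive Science} 9, 147--169.
\bibitem[Alekhnovich(2003)]{alekhnovich} Alekhnovich, M. (2003). More on average case vs approximation complexity. \emph{FOCS}.
\bibitem[Alev and Lau(2020)]{alev} Alev, V. L. and Lau, L. C. (2020). Improved analysis of higher order random walks and applications. \emph{STOC}.
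\bibitem[Anandkumar and Valluvan(2013)]{anandkumar} Anandkumar, A. and Valluvan, R. (2013). Learning loopy graphical models with latent variables: efficient methods and guarantees. \emph{Ann. Statist.} 41, 401--435.
\bibitem[Anari et al.(2020)]{anari} Anari, N., Liu, K. and Oveis Gharan, S. (2020). Spectral independence in high-dimensional expanders and applications to the hardcore model. \emph{FOCS}.
\bibitem[Arad et al.(2013)]{aklv} Arad, I., Kitaev, A., Landau, Z. and Vazirani, U. (2013). An area law and sub-exponential algorithm for 1D systems. arXiv:1301.1162.
\bibitem[Arad et al.(2016)]{akl} Arad, I., Kuwahara, T. and Landau, Z. (2016). Connecting global and local energy distributions in quantum spin models on a lattice. \emph{J. Stat. Mech.}, 033301.
\bibitem[Barvinok(2016)]{barvinok} Barvinok, A. (2016). \emph{Combinatorics and Complexity of Partition Functions}. Springer.
\bibitem[Bogdanov et al.(2008)]{bogdanov} Bogdanov, A., Mossel, E. and Vadhan, S. (2008). The complexity of distinguishing Markov random fields. \emph{RANDOM}, 331--342.
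\bibitem[Bresler(2015)]{bresler15} Bresler, G. (2015). Efficiently learning Ising models on arbitrary graphs. \emph{STOC}.
\bibitem[Bresler et al.(2019)]{bkm} Bresler, G., Koehler, F. and Moitra, A. (2019). Learning restricted Boltzmann machines via influence maximization. \emph{STOC}. arXiv:1805.10262.
\bibitem[Bresler et al.(2013)]{bms} Bresler, G., Mossel, E. and Sly, A. (2013). Reconstruction of Markov random fields from samples: some observations and algorithms. \emph{SIAM J. Comput.} 42, 563--578.
\bibitem[Chandrasekaran et al.(2026)]{cgmv} Chandrasekaran, G., Gaitonde, J., Moitra, A. and Vasilyan, A. (2026). Low-degree learning from localization schemes. arXiv:2604.06109.
\bibitem[Chen et al.(2021)]{chen} Chen, Z., Liu, K. and Vigoda, E. (2021). Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. \emph{STOC}.
\bibitem[Eldan et al.(2022)]{eldan} Eldan, R., Koehler, F. and Zeitouni, O. (2022). A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields} 182, 1035--1051.
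\bibitem[Feldman et al.(2017)]{feldman} Feldman, V., Grigorescu, E., Reyzin, L., Vempala, S. and Xiao, Y. (2017). Statistical algorithms and a lower bound for detecting planted cliques. \emph{J. ACM} 64.
\bibitem[Feng et al.(2026)]{feng} Feng, W., Yang, X., Yu, Y. and Zhang, Y. (2026). Learning $\mathsf{AC}^0$ under locally sampleable graphical models. arXiv:2607.08303.
\bibitem[Gallager(1963)]{gallager} Gallager, R. G. (1963). \emph{Low-Density Parity-Check Codes}. MIT Press.
\bibitem[Goel(2020)]{goel} Goel, S. (2020). Learning Ising and Potts models with latent variables. \emph{AISTATS}, 3557--3566.
\bibitem[Goel et al.(2020)]{gkk} Goel, S., Klivans, A. and Koehler, F. (2020). From Boltzmann machines to neural networks and back again. \emph{NeurIPS}.
\bibitem[Gy\"orfi et al.(2002)]{gyorfi} Gy\"orfi, L., Kohler, M., Krzy\.zak, A. and Walk, H. (2002). \emph{A Distribution-Free Theory of Nonparametric Regression}. Springer.
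\bibitem[Kaufman and Oppenheim(2020)]{kaufman} Kaufman, T. and Oppenheim, I. (2020). High order random walks: beyond spectral gap. \emph{Combinatorica} 40, 245--281.
\bibitem[Kearns(1998)]{kearns} Kearns, M. (1998). Efficient noise-tolerant learning from statistical queries. \emph{J. ACM} 45, 983--1006.
\bibitem[Klartag and Putterman(2023)]{klartag} Klartag, B. and Putterman, E. (2023). Spectral monotonicity under Gaussian convolution. \emph{Ann. Fac. Sci. Toulouse Math.} 32.
\bibitem[Klivans and Meka(2017)]{klivans} Klivans, A. and Meka, R. (2017). Learning graphical models using multiplicative weights. \emph{FOCS}.
\bibitem[Kumar and Deb(2026)]{kumar} Kumar, S. and Deb, N. (2026). Sample complexity bounds for categorical Markov random fields via discrete diffusions. arXiv preprint.
\bibitem[Levin and Peres(2017)]{levin} Levin, D. and Peres, Y. (2017). \emph{Markov Chains and Mixing Times}, 2nd ed. AMS.
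\bibitem[Liu et al.(2026)]{liu} Liu, H., Wang, C., Yin, Y. and Zhou, C. (2026). Exact local sampling from coupling independence. arXiv:2612.31093.
\bibitem[Marcus et al.(2015)]{marcus} Marcus, A., Spielman, D. and Srivastava, N. (2015). Interlacing families I: bipartite Ramanujan graphs of all degrees. \emph{Ann. of Math.} 182, 307--325.
\bibitem[Moitra and Saks(2013)]{moitrasaks} Moitra, A. and Saks, M. (2013). A polynomial time algorithm for lossy population recovery. \emph{FOCS}.
\bibitem[Risteski and Vuong(2026)]{risteski} Risteski, A. and Vuong, T.-D. (2026). A computational phase transition for learning-to-sample from Ising models. arXiv:2605.24752.
\bibitem[Rivlin(1990)]{rivlin} Rivlin, T. J. (1990). \emph{Chebyshev Polynomials}, 2nd ed. Wiley.
\bibitem[Salakhutdinov and Hinton(2009)]{salakhutdinov} Salakhutdinov, R. and Hinton, G. (2009). Deep Boltzmann machines. \emph{AISTATS}.
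\end{thebibliography}

\appendix

\section{Preliminary lemmas}

\subsection{Chebyshev polynomials}

We use the following classical facts \citep{rivlin}. We have $|\Ch_r|\le1$ on
$[-1,1]$, and $|\Ch_r(y)|\le(2|y|)^r$ for $|y|\ge1$. A real polynomial of degree
at most $r$ that is bounded by one on $[-1,1]$ is bounded in absolute value by
$\Ch_r(y)$ at every $y\ge1$. Finally, for $0<u<1$ and $z=(1+u)/(1-u)$,
\[
 \Ch_r\Bigl(\frac{1+u^2}{1-u^2}\Bigr)=\frac{z^r+z^{-r}}2 .
\]
Since $2u\le\log z\le2u/(1-u)$, it follows that
\begin{equation}\label{eq:cheb}
 \tfrac12e^{2ru}\le\Ch_r\Bigl(\frac{1+u^2}{1-u^2}\Bigr)\le e^{4ru},
 \qquad 0<u\le\tfrac12 .
\end{equation}

\subsection{Powers of the generator}

\begin{lemma}[Growth bound]\label{lem:growth}
Under Assumption~\ref{ass:local} there is $D\ge1$, depending only on
$(q,\Delta)$ in case (a) and only on $(d,W)$ in case (b), such that
\[
 \|L_A^rf\|\le2(Dr)^r
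\]
for all $A\subseteq[p]$, all $r\ge1$ and every indicator $f=\one\{X_v=a\}$.
\end{lemma}

\begin{proof}
\emph{Step 1 (A submultiplicative norm).}
For $F:[q]^V\to\mathbb R$, let $R_{v,a}F$ be obtained by setting coordinate $v$
to $a$, and let $\nabla_{v,a}=R_{v,a}-\Id$. For $I\subseteq V$ and
$a\in[q]^I$, write $R_I$ and $\nabla_I$ for the products of these operators over
$v\in I$. For $0\le\rho\le1$, define
\[
 o_I(F)=\max_{a\in[q]^I}\|\nabla_IF\|_\infty,\qquad
 N_\rho(F)=\sum_{I\subseteq V}\rho^{|I|}o_I(F),\qquad
 N'_\rho(F)=N_\rho(F)-\|F\|_\infty ,
\]
where $o_\emptyset(F)=\|F\|_\infty$ and $0^0=1$. Iterating the identity
$\nabla_{v,a}(FG)=(\nabla_{v,a}F)(R_{v,a}G)+F\,\nabla_{v,a}G$ gives
\begin{equation}\label{eq:leibniz}
 \nabla_I(FG)=\sum_{I'\subseteq I}(\nabla_{I'}F)\,(R_{I'}\nabla_{I\setminus I'}G).
\end{equation}
Therefore $N_\rho(FG)\le N_\rho(F)N_\rho(G)$. Omitting the term $I=\emptyset$
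also gives
\begin{equation}\label{eq:prime}
 N_\rho'(FG)\le\|F\|_\infty N_\rho'(G)+N_\rho'(F)\|G\|_\infty+N_\rho'(F)N_\rho'(G).
\end{equation}
If $F$ depends on at most $j$ coordinates, then
$N_\rho(F)\le(1+2\rho)^j\|F\|_\infty$.

\smallskip\noindent\emph{Step 2 (Single-site conditional laws).}
Let $\pi_{v,a}(x)$ be proportional, as $a$ ranges over $[q]$, to the product of
the potentials containing $v$, evaluated with $x_v=a$. Set it equal to $1/q$ if
all these products vanish. On the support of $\mu$ it is the conditional
probability of $X_v=a$. We claim that there are $\rho\in(0,1]$ and $K\ge1$,
depending only on the stated parameters, such that
\begin{equation}\label{eq:K}
 \sum_aN_\rho(\pi_{v,a})\le K\qquad\text{for all }v\in V.
\end{equation}
In case (a), $\pi_{v,a}$ depends on at most $\Delta$ coordinates, so we may take
$\rho=1/(2\Delta)$ and $K=eq$.

In case (b), write $\pi_{v,a}=e^{U_a}/Z$, where
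$U_a=\sum_{C\ni v}R_{v,a}\log\psi_C$ and $Z=\sum_ae^{U_a}$. Then
$\|U_a\|_\infty\le W$ and $N'_\rho(U_a)\le u:=W((1+2\rho)^d-1)$. Choose $\rho$
so small that $e^{2W}(e^u-1)\le1/2$. By \eqref{eq:prime} and induction,
$N_\rho'(U_a^j)\le(W+u)^j-W^j$. Summing the exponential series gives
\[
 N'_\rho(e^{U_a})\le e^W(e^u-1),\qquad N_\rho'(Z)\le qe^W(e^u-1).
\]
Let $G=1/Z$, so that $\|G\|_\infty\le e^W/q$. For $I\ne\emptyset$ we have
$\nabla_I(ZG)=0$. Solving \eqref{eq:leibniz} for its term $Z\nabla_IG$ and
summing over $I$, we obtain
\[
 N'_\rho(G)\le\|G\|_\infty N'_\rho(Z)N_\rho(G)\le\tfrac12N_\rho(G).
\]
Hence $N_\rho(G)\le2e^W/q$. Since $N_\rho(e^{U_a})\le e^{W+u}\le\frac32e^W$,
the bound \eqref{eq:K} holds with $K=3e^{2W}$.

\smallskip\noindent\emph{Step 3 (Iteration).}
Extend $Q_v$ to all functions on $[q]^V$ by
$Q_vF=-\sum_a\pi_{v,a}\nabla_{v,a}F$. On the support of $\mu$ this agrees with
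\eqref{eq:generator}. If $v\notin I$, then
$o_I(\nabla_{v,a}F)\le o_{I\cup\{v\}}(F)$. If $v\in I$, then
$o_I(\nabla_{v,a}F)\le o_I(F)$, because
$\nabla_{v,b}\nabla_{v,a}=-\nabla_{v,b}$. Thus, for $0\le\rho_1\le\rho$,
\[
 N_{\rho_1}(Q_vF)\le2K\sum_{I\ni v}\rho_1^{|I|-1}o_I(F).
\]
Sum over $v$, and use $j\rho_1^{j-1}(\rho_2-\rho_1)\le\rho_2^{\,j}$. For
$\rho_1<\rho_2\le\rho$, this gives
\[
 N_{\rho_1}(L_AF)\le\frac{2K}{\rho_2-\rho_1}N_{\rho_2}(F).
\]
Apply this inequality $r$ times, lowering the parameter from $\rho$ to $0$ in
equal steps. Since $N_\rho(f)\le2$, we conclude that
$\|L_A^rf\|_\infty\le2(2Kr/\rho)^r$. Take $D=2K/\rho$.
\end{proof}

\section{Proofs for low-degree approximation}

\subsection{Proof of Proposition~\ref{prop:decay}}

Let $s=|S|$ and $\eta=1/\gamma-1$. For $0\le j\le s$, let $\mathcal H_j$ be the
space of families $w=(w_A)$ indexed by the $j$-element subsets of $S$, where
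$w_A$ is a function of $X_A$. Give it the norm $\|w\|^2=\avg_A\|w_A\|^2$. Define
the up and down operators by
\[
 (\mathsf Uw)_A=\avg_{v\in A}w_{A\setminus\{v\}}\quad(|A|=j+1),\qquad
 (\mathsf Dw)_B=\avg_{v\in S\setminus B}\Pi_Bw_{B\cup\{v\}}\quad(|B|=j-1).
\]
The operators $\mathsf U:\mathcal H_j\to\mathcal H_{j+1}$ and
$\mathsf D:\mathcal H_{j+1}\to\mathcal H_j$ are adjoint. The following is the
comparison inequality of \citet{alev} in our setting.

\begin{lemma}[Up and down steps]\label{lem:updown}
For $1\le j\le s-1$ and $w\in\mathcal H_j$,
\[
 \|w\|^2-\|\mathsf Uw\|^2\ge\frac j{j+1}\Bigl(1-\frac{\eta}{s-j}\Bigr)
 \bigl(\|w\|^2-\|\mathsf Dw\|^2\bigr).
\]
\end{lemma}

\begin{proof}
Expanding the square gives
\begin{equation}\label{eq:expand}
 \|\mathsf Uw\|^2=\frac{\|w\|^2}{j+1}+\frac j{j+1}
 \avg_{|B|=j-1}\ \avg_{u\ne v\in S\setminus B}\ip{w_{B\cup\{u\}}}{w_{B\cup\{v\}}} .
\end{equation}
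Fix $B$, and put $m=s-j+1$, $\bar w=(\mathsf Dw)_B$,
$z_v=w_{B\cup\{v\}}-\bar w$ and $F=\sum_{v\in S\setminus B}z_v$. Then
$\Pi_BF=0$, so $F$ is orthogonal to $\bar w$. For $u\notin B$ we have
$Q_uz_v=0$ unless $u=v$. Assumption~\ref{ass:gap} therefore gives
\[
 \|F\|^2\le\gamma^{-1}\sum_v\|Q_vz_v\|^2\le(1+\eta)\sum_v\|z_v\|^2 .
\]
It follows that the inner average in \eqref{eq:expand} equals
\[
 \|\bar w\|^2+\frac{\|F\|^2-\sum_v\|z_v\|^2}{m(m-1)}
 \le\|\bar w\|^2+\frac\eta{s-j}\avg_v\|z_v\|^2 .
\]
Also $\avg_v\|z_v\|^2=\avg_v\|w_{B\cup\{v\}}\|^2-\|\bar w\|^2$. After averaging
over $B$, the right-hand side becomes
$\|\mathsf Dw\|^2+\frac\eta{s-j}(\|w\|^2-\|\mathsf Dw\|^2)$. Substituting this
into \eqref{eq:expand} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
We may assume that $\|g\|=1$, which forces $s>k$. Set
$\theta=\frac k2(\delta/4)^{2/\gamma}$. If $k<8/(\gamma\delta)$, then
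$\theta\le\gamma^{-1}4^{1-2/\gamma}\le1/4$, and the claim is trivial because
$2e^{-1/4}>1$. We therefore assume that $\delta s\ge8/\gamma$.

Let $w^j=(\Pi_Ag)_{|A|=j}$ and $a_j=\|w^j\|^2$. Then $\mathsf Dw^{j+1}=w^j$.
The sequence $a_j$ is nondecreasing, with $a_j=0$ for $j\le k$ and $a_s=1$. Let
$j_0>k$ be the first index with $a_{j_0}>0$, and define
\[
 e_j=j\Bigl(1-\frac{a_{j-1}}{a_j}\Bigr),\qquad j_0\le j\le s .
\]
Thus $e_{j_0}=j_0>k$. For $j_0\le j<s$, adjointness and the Cauchy--Schwarz
inequality give
\[
 a_j=\ip{w^{j+1}}{\mathsf Uw^j}\le\sqrt{a_{j+1}}\,\|\mathsf Uw^j\|,
 \qquad\text{so}\qquad
 \frac{a_j}{a_{j+1}}\le\frac{\|\mathsf Uw^j\|^2}{a_j}.
\]
Together with Lemma~\ref{lem:updown}, this yields the recursion
\begin{equation}\label{eq:recursion}
 e_{j+1}\ge\Bigl(1-\frac\eta{s-j}\Bigr)e_j .
\end{equation}

Let $j_0\le l\le(1-\delta/4)s$. For $j<l$ we have $s-j\ge\delta s/4\ge2\eta$.
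We can therefore iterate \eqref{eq:recursion} using $1-x\ge e^{-2x}$ on
$[0,1/2]$. Since $\sum_{j=0}^{l-1}(s-j)^{-1}\le\log(s/(s-l))\le\log(4/\delta)$,
we get $e_l\ge k(\delta/4)^{2\eta}$. If $l>j_0$, this implies
\[
 \frac{a_{l-1}}{a_l}=1-\frac{e_l}{l}\le\exp\Bigl(-\frac ks\Bigl(\frac\delta4\Bigr)^{2\eta}\Bigr).
\]
Let $j_1=\lfloor(1-\delta/2)s\rfloor$. If $a_{j_1}>0$, multiply these bounds
over the integers $l$ with $j_1<l\le(1-\delta/4)s$. There are at least
$\delta s/4-1\ge\delta s/8$ of them. Whether or not $a_{j_1}$ vanishes, we
obtain
\[
 a_{j_1}\le\exp\Bigl(-\frac k2\Bigl(\frac\delta4\Bigr)^{2\eta+1}\Bigr)\le e^{-\theta}.
\]

Finally, let $A$ be the random set with parameter $t\le1-\delta$. Given its
size, $A$ is uniform, so $\E_t\|\Pi_Ag\|^2=\E_t\,a_{|A|}$. The variable $s-|A|$
is binomial with mean at least $\delta s$. The Chernoff bound gives
$\Pr(|A|>j_1)\le e^{-\delta s/8}\le e^{-\theta}$. Hence
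$\E_t\,a_{|A|}\le2e^{-\theta}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:krylov}}

\begin{proof}
Put $\Lambda=8Dr$ and
\[
 y_0=\frac{\Lambda+\gamma}{\Lambda-\gamma},\qquad
 P_r(\lambda)=\frac1{\Ch_r(y_0)}\,
 \Ch_r\Bigl(\frac{\Lambda+\gamma-2\lambda}{\Lambda-\gamma}\Bigr).
\]
Then $P_r(0)=1$. For $\gamma\le\lambda\le\Lambda$, the argument of $\Ch_r$ lies
in $[-1,1]$. For $\lambda>\Lambda$, its absolute value lies in
$[1,4\lambda/\Lambda]$. Consequently,
\begin{equation}\label{eq:Pbound}
 |P_r(\lambda)|\le\frac{1+(8\lambda/\Lambda)^r}{\Ch_r(y_0)},\qquad\lambda\ge\gamma .
\end{equation}
The self-adjoint operator $L_A$ vanishes on the range of $\Pi_A$. By
Assumption~\ref{ass:gap}, its eigenvalues on the orthogonal complement are at
least $\gamma$. Thus $P_r(L_A)f-\Pi_Af=P_r(L_A)(f-\Pi_Af)$. Expanding in
eigenvectors and applying \eqref{eq:Pbound} and Lemma~\ref{lem:growth}, we get
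\[
 \|P_r(L_A)f-\Pi_Af\|\le\frac{\|f\|+(8/\Lambda)^r\|L_A^rf\|}{\Ch_r(y_0)}
 \le\frac3{\Ch_r(y_0)} .
\]
The lower bound in \eqref{eq:cheb}, with $u=\sqrt{\gamma/\Lambda}\le1/2$, gives
$\Ch_r(y_0)\ge\frac12\exp(\sqrt{\gamma r/(2D)})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

\begin{proof}
Let $f=\one\{X_v=a\}$, $k=k(\eps)$ and $\ell=\log(14/\eps)>1$. Choose
\[
 r=\Bigl\lceil\frac{8D\ell^2}{\gamma}\Bigr\rceil,\qquad
 \omega=\sqrt{\frac{\gamma r}{2D}},\qquad
 \delta=\frac{\gamma}{128Dr}.
\]
Then $r\le9D\ell^2/\gamma$, $2\ell\le\omega\le3\ell$ and
$4r\sqrt\delta=\omega/2$. Moreover $4/\delta\le(68D\ell/\gamma)^2$, so
\eqref{eq:degree} implies
\begin{equation}\label{eq:klarge}
 k\ge12\ell\,(68D\ell/\gamma)^{4/\gamma}\ge4\omega\,(4/\delta)^{2/\gamma}.
\end{equation}

Let $g=g(X_S)$ be a unit vector orthogonal to $\cP_k(S)$, and define $\Phi$ by
\eqref{eq:Phi}. Since $\ip g{\Pi_Af}=\ip{\Pi_Ag}f$ and $\|f\|\le1$,
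Proposition~\ref{prop:decay} and \eqref{eq:klarge} give
\begin{equation}\label{eq:small}
 |\Phi(t)|\le\bigl(\E_t\|\Pi_Ag\|^2\bigr)^{1/2}\le2e^{-\omega},
 \qquad0\le t\le1-\delta .
\end{equation}

Next, define $\Psi(t)=\E_t\ip g{P_r(L_A)f}$. By Proposition~\ref{prop:krylov},
\begin{equation}\label{eq:close}
 |\Phi(t)-\Psi(t)|\le6e^{-\omega},\qquad0\le t\le1 .
\end{equation}
For $j\le r$, expanding \eqref{eq:generator} gives
\[
 \E_t\,L_A^j=\sum_{v_1,\ldots,v_j\in V}
 (1-t)^{|\{v_1,\ldots,v_j\}\cap S|}\,Q_{v_1}\cdots Q_{v_j}.
\]
Hence $\Psi$ is a polynomial in $t$ of degree at most $r$. By \eqref{eq:small}
and \eqref{eq:close}, it is bounded by $8e^{-\omega}$ on $[0,1-\delta]$. The
increasing affine map from this interval onto $[-1,1]$ sends $1$ to
$(1+\delta)/(1-\delta)$. The extremal property of $\Ch_r$ and \eqref{eq:cheb}
now show that
\[
 |\Psi(1)|\le8e^{-\omega}e^{4r\sqrt\delta}=8e^{-\omega/2}.
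\]
Applying \eqref{eq:close} at $t=1$, we conclude that
\[
 |\ip gf|=|\Phi(1)|\le14e^{-\omega/2}\le\eps .
\]
Let $h$ be the projection of $\Pi_Sf$ onto $\cP_k(S)$. If $h\ne\Pi_Sf$, take
$g=(\Pi_Sf-h)/\|\Pi_Sf-h\|$. Then $\ip gf=\|\Pi_Sf-h\|$, which proves the
theorem.
\end{proof}

\section{Proofs for estimation}

\begin{lemma}[From conditional laws to the joint law]\label{lem:chain}
For any nonnegative functions $\widehat m_{i,a}$, the law \eqref{eq:estimator}
satisfies
\[
 \TV(\mu^\star,\widehat\mu)\le\sum_{i=1}^p\sum_{a=1}^q\|\widehat m_{i,a}-m_{i,a}\| .
\]
\end{lemma}

\begin{proof}
Fix $i$ and a prefix in the support of $\mu^\star$. Normalizing the vector
$\widehat m_{i,\cdot}$ moves it in $\ell_1$ by
$|1-\sum_a\widehat m_{i,a}|\le\sum_a|\widehat m_{i,a}-m_{i,a}|$. The same holds
when the vector is zero and is replaced by the uniform law. The two conditional
laws are therefore within $\sum_a|\widehat m_{i,a}-m_{i,a}|$ in total variation.
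Couple the coordinates in order, using an optimal coupling while the prefixes
agree. The probability that the first disagreement occurs at $i$ is at most
$\sum_a\E|\widehat m_{i,a}(X_{<i})-m_{i,a}(X_{<i})|$. Sum over $i$ and apply
Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
We use Theorem~11.3 of \citet{gyorfi}. Suppose that the regression function $m$
and the conditional variance of the response are both bounded by one. Then, for
every covariate distribution, the least squares fit over a linear space
$\mathcal F$, truncated to $[-1,1]$, satisfies
\[
 \E\|\widehat m-m\|^2\le C_0\frac{(1+\log n)\dim\mathcal F}{n}
 +8\inf_{h\in\mathcal F}\|h-m\|^2 ,
\]
where $C_0$ is an absolute constant. In our case $m_{i,a}\geq0$, so truncating
further to $[0,1]$ can only reduce the error. Apply Theorem~\ref{thm:approx}
with $S=[i-1]$, $v=i$ and accuracy $\eps/(4pq)$. With $C=2C_0$, we obtain
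\[
 \E\|\widehat m_{i,a}-m_{i,a}\|^2\le\frac{\eps^2}{2p^2q^2}+\frac{8\eps^2}{16p^2q^2}
 =\Bigl(\frac\eps{pq}\Bigr)^2 .
\]
Lemma~\ref{lem:chain} and Jensen's inequality give the error bound. The normal
equations have integer entries at most $n$ and dimension at most $(1+pq)^k$, so
they can be solved exactly in the stated time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:marginals}]
Let $k=k(\eps/(2pq))$. The population normal equations for regressing
$\one\{X_i=a\}$ on the indicators spanning $\cP_k([i-1])$ involve only marginals
of order at most $2k$. They are therefore the same for both models. Fix a common
solution for each $(i,a)$, truncate it to $[0,1]$, and form the law
\eqref{eq:estimator}. By Theorem~\ref{thm:approx} and Lemma~\ref{lem:chain},
this law is within $\eps/2$ of each observed law.
\end{proof}

\section{Proofs of the lower bounds}

Let $\mathsf u$ be the uniform law on $\{\pm1\}^p$, and write
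$\chi_I(x)=\prod_{i\in I}x_i$. We use the following standard argument.

\begin{lemma}[Query lower bound]\label{lem:sq}
Let $\mu^\star_\theta$ be a random member of a family of observed laws. Suppose
that
\[
 \E_\theta\bigl(\mu^\star_\theta(\varphi)-\mathsf u(\varphi)\bigr)^2\le\alpha,
 \qquad
 \Pr\nolimits_\theta\bigl(\TV(\mu^\star_\theta,\nu)\le1/4\bigr)\le1/3
\]
for every query $\varphi$ and every law $\nu$. Then learning the family has cost
at least $1/(3\alpha)$.
\end{lemma}

\begin{proof}
Answer each query by $\mathsf u(\varphi)$ whenever this is valid. Fix the
internal randomness of the algorithm, and consider the run in which every
answer is $\mathsf u(\varphi)$. Its queries and output do not depend on
$\theta$. The actual run differs from it with probability at most
$N\alpha/\tau^2$. Hence the success probability is at most
$N\alpha/\tau^2+1/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
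\emph{Construction.}
Let $b=\lfloor\sqrt p\rfloor$. Form $b$ blocks of $b$ observed spins, and let
any remaining spins be independent and uniform. Choose the integer $j$ with
$10^2\le b\,10^{-2j}<10^4$, so that $j=\Theta(\log p)$. For
$I=\{i_1<\cdots<i_j\}\subseteq[b]$, give each block its own latent spins
$y_1,\ldots,y_{j-1}$ and the weight
\[
 \prod_{l=1}^j\Bigl(1+\tfrac1{10}\,y_{l-1}x_{i_l}y_l\Bigr),\qquad y_0=y_j=1 .
\]
Each spin has at most four neighbors, and two spins share at most one factor.
Flipping a spin therefore changes the conditional law of each neighbor by at
most $\operatorname{artanh}(1/10)<1/8$ in total variation. By Example 1,
Assumption~\ref{ass:gap} holds with $\gamma=1/2$.

\smallskip\noindent\emph{Queries.}
When the product is expanded and summed over $y$, only the empty term and the
full term survive. The observed law $\mu^\star_I$ thus has density
\[
 h_I=\prod_{\text{blocks}}\bigl(1+10^{-j}\chi_I\bigr)
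\]
with respect to $\mathsf u$. The functions $h_I-1$ are orthogonal in
$L^2(\mathsf u)$, and their squared norms are at most
$(1+10^{-2j})^b\le C_1$, an absolute constant. By Bessel's inequality, the first
hypothesis of Lemma~\ref{lem:sq} holds for uniform $I$ with
$\alpha=C_1/\binom bj=p^{-\Omega(\log p)}$.

\smallskip\noindent\emph{Separation.}
The sum of $\chi_I$ over the blocks has mean at least $10\sqrt b$ under
$\mu_I^\star$, and mean zero under $\mu^\star_{I'}$ for $I'\ne I$. Its variance
is at most $b$ in both cases. Chebyshev's inequality gives
$\TV(\mu^\star_I,\mu^\star_{I'})\ge23/25$. Hence any law is within $1/4$ of at
most one member, and Lemma~\ref{lem:sq} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unclamped}]
\emph{Construction.}
Let $p$ be a large multiple of $150$, and let $m=p/50$. By
\citet[Chapter~2]{gallager}, there are an absolute constant $c_0>0$ and a binary
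$m\times p$ matrix, with three ones in each column and $150$ in each row, whose
kernel $\mathcal K$ over $\mathbb F_2$ has no nonzero vector of weight less than
$c_0p$. Let $\partial i\subseteq[m]$ be the support of column $i$. For
$\theta\in\{\pm1\}^p$, define
\[
 \mu_\theta(x,y)=2^{-p-m}\prod_{i=1}^p\Bigl(1+\tfrac12\,\theta_ix_i\chi_{\partial i}(y)\Bigr),
 \qquad x\in\{\pm1\}^p,\ y\in\{\pm1\}^m ,
\]
with $y$ latent. The degree is at most $450$. Under $\mu_\theta$, the vector $Y$
is uniform, and the signs $Z_i=\theta_iX_i\chi_{\partial i}(Y)$ are independent
of each other and of $Y$, with mean $1/2$.

\smallskip\noindent\emph{Proof of (i).}
Let $\sigma_j$ flip $y_j$ together with the $150$ spins $x_i$ for which
$j\in\partial i$. This map leaves $Z$ unchanged. The Efron--Stein inequality for
the independent variables $(Y,Z)$ gives
\[
 \operatorname{Var}(F)\le\sum_{i=1}^p\|Q_iF\|^2+\frac14\sum_{j=1}^m\|F-F\circ\sigma_j\|^2 .
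\]
Write $\sigma_j$ as a sequence of $151$ single flips. Each flip changes
$\mu_\theta$ by a factor of at most $3^{150}$, so all single-site conditional
probabilities are also bounded below by an absolute constant. The triangle
inequality and a change of measure show that $\|F-F\circ\sigma_j\|^2$ is at most
an absolute constant times the sum of $\|Q_vF\|^2$ over the flipped spins $v$.
Each spin is flipped by at most three of the maps $\sigma_j$, which proves (i).

\smallskip\noindent\emph{Proof of (ii).}
Identify subsets of $[p]$ with binary vectors. Then
\begin{equation}\label{eq:fourier}
 \mu^\star_\theta(\chi_I)=2^{-|I|}\chi_I(\theta)\,\one\{I\in\mathcal K\},
\end{equation}
so all marginals of order less than $c_0p$ are uniform. Let
\[
 \mathcal E_\theta=\Bigl\{x:\ \max_y\sum_i\theta_ix_i\chi_{\partial i}(y)\ge p/4\Bigr\}.
\]
Taking $y=Y$ and applying Hoeffding's inequality gives
$\mu^\star_\theta(\mathcal E_\theta)\ge1-e^{-p/32}$. On the other hand, a union
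bound over $y$ gives $\mathsf u(\mathcal E_\theta)\le2^me^{-p/32}\le e^{-p/64}$.
This proves (ii).

\smallskip\noindent\emph{Proof of (iii).}
Let $\theta$ be uniform. By \eqref{eq:fourier} and Parseval's identity, every
query $\varphi$, with Fourier coefficients $\widehat\varphi(I)$, satisfies
\[
 \E_\theta\bigl(\mu^\star_\theta(\varphi)-\mathsf u(\varphi)\bigr)^2
 =\sum_{I\in\mathcal K\setminus\{\emptyset\}}4^{-|I|}\widehat\varphi(I)^2\le4^{-c_0p}.
\]
The union bound above also gives $\E_\theta\,\nu(\mathcal E_\theta)\le e^{-p/64}$
for every fixed law $\nu$. If $\TV(\mu^\star_\theta,\nu)\le1/4$, then
$\nu(\mathcal E_\theta)\ge1/2$ for large $p$. By Markov's inequality, this has
probability at most $2e^{-p/64}\le1/3$. Lemma~\ref{lem:sq} now gives a cost of at
least $4^{c_0p}/3$.
\end{proof}

\end{document}
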